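\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PFA}{\mathrm{PFA}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\axB}{(\mathrm{B})}
\newcommand{\axT}{(\mathrm{T})}
\newcommand{\axR}[1]{(\mathrm{R}_{#1})}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{There may be no generalized Souslin lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 54F05, 03E35; Secondary: 03E55, 03E57, 54A35, 54E35}
\keywords{generalized ordered space, perfect space, non-archimedean space, Souslin line, proper forcing axiom}

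\begin{abstract}
We prove that it is consistent, relative to two supercompact cardinals, that every perfect generalized ordered space has a dense set which is a countable union of closed discrete sets. This settles a problem of Maurice. In the same model every perfect non-archimedean space is metrizable, and so is every perfect generalized ordered space with a point-countable base. This settles problems of Nyikos and Heath. We also show that, after a supercompact cardinal is collapsed to $\omega_2$, every counterexample has an open subspace whose topology has an Aronszajn tree as a $\pi$-base.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{ST}, Solovay and Tennenbaum showed that a Souslin line cannot be constructed in ZFC. Their work gives the following.

\begin{thm}\cite{ST}\label{ST_thm}
Assume $\MA_{\aleph_1}$. Every linearly ordered topological space with the countable chain condition is separable.
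\end{thm}

Both the hypothesis and the conclusion have versions which put no bound on the size of the space. A space is \emph{perfect} if each of its open sets is an $F_\sigma$, and a subset of a space is \emph{$\sigma$-discrete} if it is a union of countably many closed discrete sets. A \emph{generalized ordered space}, or \emph{GO-space}, is a subspace of a linearly ordered topological space. A GO-space with the countable chain condition is perfect and Lindel\"of, so its $\sigma$-discrete subsets are countable. Adapting the terminology of \cite{QT}, we call a perfect GO-space with no $\sigma$-discrete dense subset a \emph{generalized Souslin line}.

Maurice asked in the 1970s whether a generalized Souslin line can be constructed in ZFC (see \cite{vW}, \cite{BL02}, \cite{BL07}). Two other problems have a similar history. Heath asked for a ZFC example of a nonmetrizable perfect GO-space with a point-countable base. Nyikos asked for a ZFC example of a nonmetrizable perfect \emph{non-archimedean} space, that is, one with a base any two members of which are disjoint or nested (see \cite{Ny}). A Souslin line yields examples of all three kinds, and the work of Qiao and Tall \cite{QT} shows that the three problems are equivalent (see also \cite{BHL}, \cite{BL02}).

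Martin's Axiom does not suffice to rule out such spaces, by a result of Qiao \cite{Qi}. Todorcevic \cite{To} proved that if $\MA_{\aleph_1}$ holds and there are no weak Kurepa trees, then every perfect non-archimedean space of weight $\aleph_1$ is metrizable. Together with \cite{QT}, this shows that ZFC provides no generalized Souslin line of density $\aleph_1$. As far as we know, no model has been found which excludes examples of all densities. Our main theorem gives such a model, and it applies to a wider class of spaces.

\begin{thm}\label{main_thm}
If there are two supercompact cardinals, then there is a forcing extension satisfying $\PFA$ in which every perfect, first countable, monotonically normal space has a $\sigma$-disjoint $\pi$-base.
\end{thm}

\begin{thm}\label{problems_thm}
The following statements hold in the model of Theorem \ref{main_thm}.
\begin{enumerate}
\item\label{maurice} Every perfect GO-space has a $\sigma$-discrete dense subset.
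\item\label{nyikos} Every perfect non-archimedean space is metrizable.
\item\label{heath} Every perfect GO-space with a point-countable base is metrizable.
\item\label{embed} Every perfect GO-space embeds topologically into a perfect linearly ordered topological space.
\end{enumerate}
\end{thm}

\noindent
Thus, granting the consistency of the large cardinals, (\ref{maurice})--(\ref{heath}) are independent of ZFC. Item (\ref{embed}) shows that the embedding problem of Bennett and Lutzer (see \cite{BL02}) consistently has a positive answer.

Our strategy comes from Lamei Ramandi and Moore \cite{LM}, who built on \cite{IM} and \cite{Mo} to obtain a model with no minimal non $\sigma$-scattered linear order. They defeat minimality by thinning an order while keeping it non $\sigma$-scattered. Aronszajn types are treated separately, by a consequence of $\PFA$ which is forced by adding generic subtrees. For the remaining orders a closed forcing adds a witness, the rest of the forcing preserves it, and a supercompact cardinal reflects it.

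A Souslin line is also a minimal object: it is nonseparable, but its nowhere dense subsets are separable. We will thin a generalized Souslin line by adding a generic subtree to a tree of its open sets. The closed set determined by this subtree is not a $G_\delta$, and no further $\sigma$-closed forcing can make it one. As in the posets of \cite{Mo} and \cite{LM}, conditions carry promises which keep the subtree from dying out. When the tree is nowhere small and nowhere Aronszajn, these promises can be taken to be single paths, and the forcing is then closed.

There is an obstacle to carrying this out at $\omega_1$, as is done in \cite{LM}: forcing away the small examples may destroy the witnesses for the large ones. We therefore work at $\omega_2$. There $\PFA$ excludes both the small trees and the Aronszajn trees, and $\PFA$ survives the collapse which provides the reflection. At $\omega_1$ the argument still gives a classification.

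\begin{thm}\label{CH_thm}
If there is a supercompact cardinal, then there is a forcing extension satisfying CH in which the following holds. Every perfect, first countable, monotonically normal space either has a $\sigma$-disjoint $\pi$-base, or has a nonempty open subspace with a $\pi$-base which is an Aronszajn tree under reverse inclusion.
\end{thm}

Section \ref{prelim:sec} collects background, states the axioms we use, and derives Theorem \ref{problems_thm} from Theorem \ref{main_thm}. Section \ref{trees:sec} analyzes trees of open sets. In Section \ref{analysis:sec} we deduce the conclusions of Theorems \ref{main_thm} and \ref{CH_thm} from the axioms, and in Section \ref{consistency:sec} we force the axioms. Some questions are listed in Section \ref{questions:sec}.

\section{Preliminaries}\label{prelim:sec}

All spaces are Hausdorff. A \emph{$\pi$-base} for $X$ is a family of nonempty open sets such that every nonempty open set contains one of them. A family is \emph{$\sigma$-disjoint} if it is a countable union of pairwise disjoint families. The next definition is from \cite{HLZ}, in the form given in \cite{Bo}.

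\begin{defn}
A space $X$ is \emph{monotonically normal} if to each open $U$ and $x \in U$ one can assign an open set $\mu(x,U)$ with $x \in \mu(x,U) \subseteq U$, in such a way that $\mu(x,U) \cap \mu(y,V) \neq \emptyset$ implies $x \in V$ or $y \in U$.
\end{defn}

Monotonically normal spaces are regular. Monotone normality, perfectness and first countability all pass to open subspaces. The following three facts are well known, and we include the short proofs.

\begin{fact}\label{classes}
Perfect GO-spaces and perfect non-archimedean spaces are first countable and monotonically normal.
\end{fact}

\begin{proof}
GO-spaces are monotonically normal by \cite{HLZ}. If $x$ is a point of a perfect GO-space, write $\{x\} = \bigcap_n U_n$ for a decreasing sequence of convex open sets. We may assume that $U_0 \subseteq (\leftarrow,x]$ if this ray is open, and likewise for $[x,\rightarrow)$. Then every convex open neighborhood of $x$ contains some $U_n$.

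Now let $\Bcal$ be a base whose members are pairwise disjoint or nested. Any choice of $\mu(x,U) \in \Bcal$ with $x \in \mu(x,U) \subseteq U$ witnesses monotone normality. Suppose that $x$ is not isolated and $\{x\} = \bigcap_n B_n$ with $B_n \in \Bcal$. A member of $\Bcal$ containing $x$ cannot lie inside every $B_n$, so it contains one of them.
\end{proof}

\begin{fact}\label{dense}
A perfect space with a $\sigma$-disjoint $\pi$-base has a $\sigma$-discrete dense subset.
\end{fact}

\begin{proof}
Choose a point from each member of the $\pi$-base. It suffices to show that the set $D$ of points chosen from one disjoint subfamily $\Acal$ is $\sigma$-discrete. Write $\bigcup \Acal = \bigcup_n F_n$ with each $F_n$ closed. Then each $D \cap F_n$ is closed and discrete.
\end{proof}

\begin{fact}\label{metrizable}
A non-archimedean space with a $\sigma$-discrete dense subset is metrizable.
\end{fact}

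\begin{proof}
Let $\Bcal$ be a base as above, and let $D_n$ $(n < \omega)$ be an increasing sequence of closed discrete sets with dense union. Let $A_n(x)$ be the union of all $B \in \Bcal$ such that $x \in B$ and $|B \cap D_n| \leq 1$. For each $n$ the sets $A_n(x)$ partition the space into open sets, and so they form a discrete family. If $x$ is not isolated and $x \in B \in \Bcal$, then $B$ contains two points of some $D_n$, and hence $A_n(x) \subseteq B$. Every isolated point lies in some $D_n$. Thus the space has a $\sigma$-discrete base, and Bing's metrization theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{problems_thm} from Theorem \ref{main_thm}]
Items (\ref{maurice}) and (\ref{nyikos}) follow from the three facts. Let $X$ be a perfect GO-space with a $\sigma$-discrete dense subset. Bennett and Lutzer proved that $X$ is metrizable if it has a point-countable base (see \cite{BL84}, \cite{BL02}). Shi \cite{Sh} proved that $X$ embeds into a perfect linearly ordered topological space. So (\ref{maurice}) implies (\ref{heath}) and (\ref{embed}).
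\end{proof}

\begin{defn}
A nonempty space is \emph{deep} if none of its nonempty open subspaces has a $\sigma$-disjoint $\pi$-base.
\end{defn}

A deep space has no isolated points.

\begin{fact}\label{deep}
A space with no $\sigma$-disjoint $\pi$-base has a deep open subspace.
\end{fact}

\begin{proof}
Take a maximal disjoint family of nonempty open sets which have $\sigma$-disjoint $\pi$-bases. If its union were dense, these $\pi$-bases would combine into a $\sigma$-disjoint $\pi$-base for the whole space. So the complement of the closure of the union is nonempty, and by maximality it is deep.
\end{proof}

We now state the axioms. For a regular cardinal $\lambda$, a \emph{$\lambda$-Aronszajn tree} is a tree of height $\lambda$ whose levels and chains all have cardinality less than $\lambda$.

\begin{defn}
$\axB$ is the statement that for every tree $S$ of height at most $\omega_1$ and cardinality at most $\aleph_1$, there is $f : S \to \omega$ such that whenever $s \leq t$, $s \leq u$ and $f(s) = f(t) = f(u)$, the nodes $t$ and $u$ are comparable. $\axT$ is the statement that there are no $\omega_2$-Aronszajn trees.
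\end{defn}

\begin{thm}\cite[\S 7]{Ba}\label{PFA_trees}
$\PFA$ implies $\axB$ and $\axT$.
\end{thm}

A poset is \emph{$({<}\lambda)$-closed} if every decreasing sequence of length less than $\lambda$ has a lower bound.

\begin{thm}\cite{KY}\label{PFA_pres}
$\PFA$ is preserved by $({<}\omega_2)$-closed forcing.
\end{thm}

In a generic extension, a ground model space is always given the topology generated by its ground model open sets. The last axiom plays the part which $(*)$ plays in \cite{LM}.

\begin{defn}
Let $\lambda$ be regular and uncountable. $\axR{\lambda}$ is the following statement. Suppose that $X$ is a first countable space, $P$ is a separative $({<}\lambda)$-closed poset, and $\dot O$ is a $P$-name for an open subset of $X$. If for every $\sigma$-closed poset $Q$ the product $P \times Q$ forces that $\dot O$ is not an $F_\sigma$, then $X$ is not perfect.
\end{defn}

We write $\Col(\lambda,\theta)$ for the usual $({<}\lambda)$-closed poset adding a map from $\lambda$ onto $\theta$, and $\Col(\lambda,{<}\kappa)$ for the Levy collapse.

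\begin{fact}\label{absorb}
(See \cite[\S 14]{Cu}.) Suppose that $\lambda$ is regular, $\theta^{<\lambda} = \theta \geq \lambda$, and $P$ is a separative $({<}\lambda)$-closed poset of cardinality at most $\theta$. Then $P \times \Col(\lambda,\theta)$ is forcing equivalent to $\Col(\lambda,\theta)$.
\end{fact}

\section{A rough classification of trees of open sets}\label{trees:sec}

\begin{defn}
A \emph{$\pi$-tree} for a space $X$ is a $\pi$-base $T$ such that:
\begin{itemize}
\item $T$ is a tree under reverse inclusion;
\item incomparable members of $T$ are disjoint;
\item every member of $T$ has at least two immediate successors.
\end{itemize}
\end{defn}

Members of $T$ are called \emph{nodes}. For a node $s$, the set $T[s] = \{t \in T : t \subseteq s\}$ is a $\pi$-tree for the subspace $s$. A \emph{path} is a chain in $T$ which contains all predecessors of its members. For example, if $x \in X$, then $z_x = \{t \in T : x \in t\}$ is a path.

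For GO-spaces the next lemma amounts to the familiar partition tree. Constructions of this kind in monotonically normal spaces appear in \cite{Ga} and \cite{WZ}, and we claim no novelty for it.

\begin{lem}\label{pi_tree}
Every nonempty, first countable, monotonically normal space $X$ without isolated points has a $\pi$-tree.
\end{lem}

\begin{proof}
We construct disjoint families $T_\alpha$ of nonempty open sets, together with a point $x_t \in t$ for each $t \in T_\alpha$. Let $T_0 = \{X\}$. If $\alpha$ is a limit ordinal, let $T_\alpha$ consist of all nonempty sets of the form $\operatorname{int} \bigcap_{\beta < \alpha} t_\beta$, where $t_\beta \in T_\beta$. In these two cases $x_t$ is chosen arbitrarily.

Suppose that $t \in T_\alpha$ and $x_t$ are given. Call an open set $u \subseteq t$ \emph{marked} if there is a point $y$ with $y \in u \subseteq \mu(y,t)$. Every nonempty open subset of $t$ contains a marked set. Since $x_t$ has a countable base and is not isolated, there are pairwise disjoint marked sets $u_k$ $(k < \omega)$ such that every neighborhood of $x_t$ contains some $u_k$. Extend $\{u_k : k < \omega\}$ to a maximal disjoint family of marked subsets of $t$. The members of this family are the immediate successors of $t$, and their union is dense in $t$. For each of them choose $x_u$ with $x_u \in u \subseteq \mu(x_u,t)$. Let $T_{\alpha+1}$ consist of the immediate successors of the members of $T_\alpha$.

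The sets strictly decrease as the level increases, so $T_\alpha$ is empty for some $\alpha$. It remains to show that $T = \bigcup_\alpha T_\alpha$ is a $\pi$-base. Suppose that $O$ is a nonempty open set containing no node. Then $O$ contains none of the points $x_t$. We first observe that
\begin{equation}\label{meets}
\text{if $y \in O$ and a node $t$ meets $\mu(y,O)$, then $y \in t$.}
\end{equation}
Indeed, some immediate successor $u$ of $t$ meets $\mu(y,O)$. Since $u \subseteq \mu(x_u,t)$ and $x_u \notin O$, monotone normality gives $y \in t$.

We now show by induction that $O \subseteq \bigcup T_\alpha$ for every $\alpha$, which is a contradiction. Let $y \in O$. If $y \in t \in T_\alpha$, then $\mu(y,O)$ meets an immediate successor of $t$, which contains $y$ by (\ref{meets}). If $\alpha$ is a limit ordinal, let $y \in t_\beta \in T_\beta$ for $\beta < \alpha$. The set $\mu(y,O)$ is covered by $T_\beta$, and by (\ref{meets}) it meets no member of $T_\beta$ other than $t_\beta$. Hence $\mu(y,O) \subseteq \bigcap_{\beta < \alpha} t_\beta$, and $y$ lies in a member of $T_\alpha$.
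\end{proof}

The following property is what will allow a closed forcing to thin out a $\pi$-tree.

\begin{defn}
Let $T$ be a $\pi$-tree and let $\lambda$ be regular and uncountable. A node $s$ is \emph{$\lambda$-wide} if there are an antichain $A \subseteq T[s]$ of cardinality $\lambda$ and a set $Z$ of fewer than $\lambda$ paths, each containing $s$, such that every proper predecessor of a member of $A$ belongs to some path in $Z$.
\end{defn}

\begin{lem}\label{trichotomy}
If $s$ is a node of a $\pi$-tree $T$, then one of the following holds:
\begin{itemize}
\item $s$ is $\lambda$-wide;
\item $T[s]$ has cardinality less than $\lambda$;
\item $T[s]$ is a $\lambda$-Aronszajn tree.
\end{itemize}
\end{lem}

\begin{proof}
Suppose first that for some $\alpha < \lambda$, level $\alpha$ of $T[s]$ has at least $\lambda$ members. Take the least such $\alpha$, noting that $\alpha > 0$, and let $A$ consist of $\lambda$ members of that level. By regularity, fewer than $\lambda$ nodes of $T[s]$ lie on earlier levels. The paths $\{t \in T : t \supseteq u\}$, for $u$ ranging over these nodes, witness that $s$ is $\lambda$-wide.

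We may therefore assume that the first $\lambda$ levels of $T[s]$ all have cardinality less than $\lambda$. If the second and third alternatives fail, there is a chain $\{u_\xi : \xi < \lambda\}$ with $u_\xi$ on level $\xi$ of $T[s]$. Let $v_\xi$ be an immediate successor of $u_\xi$ different from $u_{\xi+1}$. Then $A = \{v_\xi : \xi < \lambda\}$ is an antichain. Every proper predecessor of a member of $A$ lies on the single path $\{t \in T : t \supseteq u_\xi \text{ for some } \xi\}$, so $s$ is $\lambda$-wide.
\end{proof}

The next lemma is essentially the case of weight $\aleph_1$ treated by Todorcevic \cite{To}.

\begin{lem}\label{small}
Assume $\axB$. A space with a $\pi$-tree of cardinality at most $\aleph_1$ has a $\sigma$-disjoint $\pi$-base.
\end{lem}

\begin{proof}
List the nodes without repetition as $t_\xi$ $(\xi < \nu)$, where $\nu \leq \omega_1$. Let $S$ be the set of those $t_\xi$ which contain no $t_\eta$ with $\eta < \xi$. For any node $t$, the first listed node contained in $t$ belongs to $S$, so $S$ is a $\pi$-base. If $t_\xi \supsetneq t_\eta$ are in $S$, then $\xi < \eta$. Hence $S$ is a tree of height at most $\omega_1$. Let $f : S \to \omega$ be given by $\axB$.

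Say that $u \in S$ \emph{omits} $n$ if there is no $v \in S$ with $v \subseteq u$ and $f(v) = n$. Let $\Dcal_n$ be the set of $\subseteq$-maximal members of $S$ which omit $n$. This is a disjoint family. Given $t \in S$, put $n = f(t)$ and choose two disjoint members of $S$ inside $t$. By the choice of $f$, at least one of them omits $n$, and that one is contained in some $u \in \Dcal_n$. Now $u$ and $t$ are comparable, and $t \not\subseteq u$ because $u$ omits $n$. So $u \subseteq t$. This shows that $\bigcup_n \Dcal_n$ is a $\pi$-base.
\end{proof}

\section{An axiomatic analysis of perfect spaces}\label{analysis:sec}

Most of this section is devoted to the following proposition.

\begin{prop}\label{not_perfect}
Let $\lambda$ be regular and uncountable, and assume $\axR{\lambda}$. If a deep, first countable space has a $\pi$-tree all of whose nodes are $\lambda$-wide, then it is not perfect.
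\end{prop}

Fix such a space $X$ and such a $\pi$-tree $T$. For each node $s$ fix $A_s$ and $Z_s$ witnessing that $s$ is $\lambda$-wide. Fix also a node $s_*$.

\begin{defn}
Let $P$ consist of all pairs $p = (Z_p,W_p)$ such that:
\begin{itemize}
\item $Z_p$ is a set of fewer than $\lambda$ paths and $Z_{s_*} \subseteq Z_p$;
\item $W_p$ is a set of fewer than $\lambda$ nodes;
\item no member of $W_p$ belongs to a path in $Z_p$.
\end{itemize}
Put $p' \leq p$ if $Z_{p'} \supseteq Z_p$ and $W_{p'} \supseteq W_p$. Let $\dot O$ name the union of all nodes which belong to $W_p$ for some $p$ in the generic filter. A node is \emph{free} for $p$ if it belongs to no path in $Z_p$ and is disjoint from every member of $W_p$.
\end{defn}

The nodes in $W_p$ are being removed from the tree, and the paths in $Z_p$ are promised to remain in it.

\begin{lem}\label{free}
The poset $P$ has the following properties.
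\begin{enumerate}
\item\label{union} The coordinatewise union of a nonempty set of fewer than $\lambda$ pairwise compatible conditions is a condition. A node which is free for each of them is free for the union.
\item\label{add} Suppose that $t$ is free for $p$. Then every node contained in $t$ is free for $p$. Adding $t$ to $W_p$ produces a condition, and so does adding to $Z_p$ fewer than $\lambda$ paths which contain $t$.
\item\label{escape} If $Z_s \subseteq Z_p$, then some node contained in $s$ is free for $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (\ref{union}) follows from the definitions and the regularity of $\lambda$. For (\ref{add}), recall that paths are closed under predecessors, and note that every node on a path containing $t$ meets $t$ and therefore is not in $W_p$.

For (\ref{escape}), a node $w \in W_p$ lies on no path in $Z_s$, so it is not a proper predecessor of a member of $A_s$. Thus if $w$ meets $a \in A_s$, then $w \subseteq a$, and so $w$ meets at most one member of $A_s$. Each path also contains at most one member of $A_s$. Since $|A_s| = \lambda$, some member of $A_s$ is free for $p$.
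\end{proof}

\begin{lem}\label{indestructible}
If $Q$ is $\sigma$-closed, then $P \times Q$ forces that $\dot O$ is not an $F_\sigma$ subset of $X$.
\end{lem}

\begin{proof}
Suppose that $r_* \in P \times Q$ forces that $\dot O = \bigcup_n \dot F_n$ and that each $\dot F_n$ is closed. We say that a node is free for $(p,q) \in P \times Q$ if it is free for $p$.

\begin{claim}\label{step}
If $r \leq r_*$, $t$ is free for $r$, and $n < \omega$, then there are $r' \leq r$ and a node $t' \subseteq t$ such that $t'$ is free for $r'$ and $r' \Vdash t' \cap \dot F_n = \emptyset$.
\end{claim}

\begin{proof}
Let $r = (p,q)$. Pick $x \in t$ and a base $\{B_k : k < \omega\}$ at $x$ consisting of open subsets of $t$. Choose nodes $s_k \subseteq B_k$. The path $z_x$ contains $t$, and so does each path in each $Z_{s_k}$. By Lemma \ref{free}(\ref{add}),
\[
\bar p = \Bigl(Z_p \cup \{z_x\} \cup \bigcup_{k < \omega} Z_{s_k},\ W_p\Bigr)
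\]
is a condition. No extension $p'$ of $\bar p$ has a node containing $x$ in $W_{p'}$. Hence $(\bar p,q)$ forces that $x \notin \dot O$, and in particular that $x \notin \dot F_n$. As $\dot F_n$ is forced to be closed, there are $r' \leq (\bar p,q)$ and $k$ such that $r' \Vdash B_k \cap \dot F_n = \emptyset$. By Lemma \ref{free}(\ref{escape}), some node $t' \subseteq s_k$ is free for $r'$.
\end{proof}

By Lemma \ref{free}(\ref{escape}) applied to $s_*$, there is a node $t_*$ which is free for $r_*$. We construct disjoint families $\Acal_n \subseteq T[t_*]$, each with union dense in $t_*$, and conditions $r_{n,t} \leq r_*$ for $t \in \Acal_n$, such that $t$ is free for $r_{n,t}$. Start with $\Acal_0 = \{t_*\}$ and $r_{0,t_*} = r_*$.

Given $t \in \Acal_n$, consider the nodes $u \subseteq t$ for which there is $r \leq r_{n,t}$ such that $u$ is free for $r$ and $r \Vdash u \cap \dot F_n = \emptyset$. Every node contained in $t$ is free for $r_{n,t}$, so by Claim \ref{step} these nodes $u$ form a $\pi$-base for $t$. Choose a maximal disjoint family of them, and for each member $u$ let $r_{n+1,u}$ be a witnessing condition. Let $\Acal_{n+1}$ be the union of these families over all $t \in \Acal_n$.

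Since $X$ is deep, the $\sigma$-disjoint family $\bigcup_n \Acal_n$ is not a $\pi$-base for $t_*$. Hence there is a node $t \subseteq t_*$ which contains none of its members. For each $n$, the node $t$ meets some $t_n \in \Acal_n$, and therefore $t \subseteq t_n$. It follows that $t_{n+1} \subseteq t_n$ and that the conditions $(p_n,q_n) = r_{n,t_n}$ form a decreasing sequence.

Let $p$ be the coordinatewise union of the $p_n$ and let $q$ be a lower bound for the $q_n$. The node $t$ is free for every $p_n$, and hence for $p$. So $p' = (Z_p, W_p \cup \{t\})$ is a condition. Now $(p',q)$ forces that $t \subseteq \dot O$, and also that $t \cap \dot F_n = \emptyset$ for every $n$. Since $t$ is nonempty, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{not_perfect}]
A decreasing sequence in the separative quotient of $P$ is represented by pairwise compatible conditions. By Lemma \ref{free}(\ref{union}), the quotient is $({<}\lambda)$-closed. By Lemma \ref{indestructible}, we may apply $\axR{\lambda}$ to this quotient and $\dot O$.
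\end{proof}

\begin{prop}\label{axiomatic}
Let $X$ be a perfect, first countable, monotonically normal space.
\begin{enumerate}
\item\label{two} If $\axB$, $\axT$ and $\axR{\omega_2}$ hold, then $X$ has a $\sigma$-disjoint $\pi$-base.
\item\label{one} If $\axR{\omega_1}$ holds, then either $X$ has a $\sigma$-disjoint $\pi$-base or some nonempty open subspace of $X$ has a $\pi$-tree which is an Aronszajn tree.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $X$ has no $\sigma$-disjoint $\pi$-base. By Fact \ref{deep} we may pass to an open subspace and assume that $X$ is deep. By Lemma \ref{pi_tree} it has a $\pi$-tree $T$. Let $\lambda = \omega_2$ for (\ref{two}) and $\lambda = \omega_1$ for (\ref{one}). By Proposition \ref{not_perfect}, some node $s$ is not $\lambda$-wide. By Lemma \ref{trichotomy}, $T[s]$ has cardinality less than $\lambda$ or is a $\lambda$-Aronszajn tree.

In (\ref{two}), the second possibility contradicts $\axT$. The first gives $s$ a $\sigma$-disjoint $\pi$-base by Lemma \ref{small}, which contradicts that $X$ is deep. In (\ref{one}), $T[s]$ cannot be countable, again because $X$ is deep, so it is an Aronszajn tree.
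\end{proof}

\section{The consistency of the axioms}\label{consistency:sec}

It remains to force $\axR{\lambda}$. As in the verification of $(*)$ in \cite{LM}, the forcing which adds the witness appears as a factor of the image of our poset under a supercompactness embedding, and the remaining factor preserves the witness. The use of first countability to compare a space with its image is standard; see \cite{DTW}. The facts we use about lifting embeddings can be found in \cite{Cu}.

\begin{thm}\label{reflection}
Suppose that $\lambda$ is regular and uncountable, $\kappa > \lambda$ is supercompact, and $G \subseteq \Col(\lambda,{<}\kappa)$ is generic over $V$. Then $V[G]$ satisfies $\axR{\lambda}$.
\end{thm}

\begin{proof}
In $V[G]$, let $X$, $P$ and $\dot O$ satisfy the hypotheses of $\axR{\lambda}$, and suppose toward a contradiction that $X$ is perfect. Let $\tau$ be its topology. We may assume that the points of $X$ are ordinals. Choose a cardinal $\theta \geq \kappa$ of $V[G]$ such that $\theta^{<\lambda} = \theta$, $X \subseteq \theta$, and $\tau$, $P$ and $\dot O$ all have hereditary cardinality at most $\theta$.

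In $V$, let $j : V \to M$ be an elementary embedding with critical point $\kappa$ such that $j(\kappa) > \theta$ and $M$ is closed under $\theta$-sequences. Since $\Col(\lambda,{<}\kappa)$ has the $\kappa$-chain condition, $M[G]$ is closed under $\theta$-sequences in $V[G]$. In particular $X$, $\tau$, $P$, $\dot O$ and $j \restriction X$ belong to $M[G]$.

Write $j(\Col(\lambda,{<}\kappa)) = \Col(\lambda,{<}\kappa) \times Q$, where $Q$ is the part of the Levy collapse indexed by $[\kappa,j(\kappa))$. Then $Q$ is $\sigma$-closed in $V[G]$, and it has $\Col(\lambda,\theta)$ as a factor. By Fact \ref{absorb}, applied in $M[G]$, the posets $P \times Q$ and $Q$ are forcing equivalent there. Let $g \times h \subseteq P \times Q$ be generic over $V[G]$. There is then a filter $H \subseteq Q$, generic over $M[G]$, such that
\[
M[G][H] = M[G][g \times h].
\]
Call this model $N$. Since $j$ fixes every member of $G$, it extends in $V[G][g \times h]$ to an elementary embedding $j : V[G] \to N$.

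Let $O$ be the interpretation of $\dot O$ by $g$. Thus $O \in N$, and by hypothesis $O$ is not an $F_\sigma$ in $V[G][g \times h]$. For $U \subseteq j(X)$ write $j^{-1}[U] = \{x \in X : j(x) \in U\}$. In $N$ define
\[
O^* = \bigcup \{U \in j(\tau) : j^{-1}[U] \subseteq O\}.
\]
The set $O$ is a union of members $U$ of $\tau$, and each of these satisfies $j^{-1}[j(U)] = U$. Hence $j^{-1}[O^*] = O$. By elementarity $j(X)$ is perfect in $N$, so $O^* = \bigcup_n F_n^*$ for some closed sets $F^*_n \subseteq j(X)$. Put $F_n = j^{-1}[F_n^*]$, so that $O = \bigcup_n F_n$.

We finish by checking that each $F_n$ is closed. Let $x \in X \setminus F_n$, and let $\langle B_k : k < \omega \rangle \in V[G]$ list a base at $x$. Its image under $j$ is $\langle j(B_k) : k < \omega \rangle$, which therefore lists a base at $j(x)$. Some $j(B_k)$ is disjoint from $F_n^*$, and then $B_k$ is disjoint from $F_n$. Thus $O$ is an $F_\sigma$ in $V[G][g \times h]$, a contradiction.
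\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
Let $\kappa_0 < \kappa$ be supercompact. First force $\PFA$ by the usual iteration of length $\kappa_0$ (see \cite{Cu}). This poset has cardinality less than $\kappa$, so $\kappa$ remains supercompact. Next force with $\Col(\omega_2,{<}\kappa)$. The final model satisfies $\PFA$ by Theorem \ref{PFA_pres}, and hence $\axB$ and $\axT$ by Theorem \ref{PFA_trees}. It satisfies $\axR{\omega_2}$ by Theorem \ref{reflection}. Now apply Proposition \ref{axiomatic}(\ref{two}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{CH_thm}]
If $\kappa$ is supercompact, then $\Col(\omega_1,{<}\kappa)$ forces CH, and it forces $\axR{\omega_1}$ by Theorem \ref{reflection}. Now apply Proposition \ref{axiomatic}(\ref{one}).
\end{proof}

\section{Open questions}\label{questions:sec}

The continuum is $\aleph_2$ in the model of Theorem \ref{main_thm}, whereas the model of \cite{LM} satisfies CH.

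\begin{question}
Is it consistent with CH that there are no generalized Souslin lines?
\end{question}

In view of Theorem \ref{CH_thm}, one would like to dispose of the Aronszajn case without adding reals. The difficulty is that Lemma \ref{indestructible} would then have to be proved for a poset $Q$ which is no longer $\sigma$-closed.

We used a second supercompact cardinal to obtain $\axR{\omega_2}$, and we do not know whether this can be avoided.

\begin{question}
Does Martin's Maximum imply that there are no generalized Souslin lines? What is the consistency strength of their nonexistence?
\end{question}

Finally, first countability is automatic for the spaces in Theorem \ref{problems_thm}, but not for perfect monotonically normal spaces in general. It was used in Lemmas \ref{pi_tree} and \ref{indestructible} and in Theorem \ref{reflection}.

\begin{question}
Is it consistent that every perfect monotonically normal space has a $\sigma$-discrete dense subset?
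\end{question}

\end{document}
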